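\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{esint}
\usepackage{hyperref}

\renewcommand{\d}{\mathrm{d}}
\newcommand{\bbE}{{\mathbb E}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bbH}{{\mathbb H}}
\newcommand{\E}{{\mathrm e}}
\newcommand{\iC}{{\mathrm i}}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cn}{cn}
\DeclareMathOperator{\dn}{dn}
\DeclareMathOperator{\Div}{div}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title[Willmore Energy of Klein Bottles]
      {On the Willmore energy\\ of Klein bottles}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Lawson's bipolar surface $\tilde\tau_{3,1}\subset S^4$ is shown to be,
up to M\"obius transformations, the unique minimizer of the Willmore energy
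among immersed Klein bottles in spheres of all dimensions.
This was conjectured by Hirsch and M\"ader-Baumdicker.

The main tool is a form of the conformal volume inequality of Li and Yau
in which the M\"obius transformation varies from point to point
of the surface.
\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}\label{sec: intro}

\subsection{Conformal volume and Willmore energy}
Li and Yau~\cite{Li-Yau} devised the conformal volume partly in order
to estimate the \emph{Willmore energy}
$$
W(F)=\int_M\bigl(1+|H|^2\bigr)\,\d A
$$
of a smooth immersion $F:M\to S^n$ of a closed surface. Here $H$ is half
the trace of the second fundamental form. The energy is M\"obius invariant,
and stereographic projection turns it into $\int|H|^2\,\d A$ for surfaces
in~$\bbE^n$.

Their method is to choose a M\"obius transformation $\psi$ so that
$\psi{\circ}F$ has mean value zero, to bound the area of $\psi{\circ}F$
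from below by an eigenvalue inequality, and to observe that this area
is at most $W(F)$. For the projective plane, which has only one conformal
structure, this gives the sharp bound $W\ge6\pi$.

For tori it does not suffice. Montiel and Ros~\cite{Montiel-Ros} and
Bryant~\cite{Bryant} computed the conformal volume in part of the moduli
space, and Bryant bounded it from above in the rest. Their results show that
it is less than $2\pi^2$ for every rectangular torus other than the square
one. The Willmore conjecture, $W\ge2\pi^2$ for tori, was proved
by Marques and Neves~\cite{Marques-Neves} in~$S^3$ using min-max theory,
and recently by Ni and Wang~\cite{Ni-Wang-tori} in every~$S^n$
using the tangent Gauss map.

\subsection{The case of Klein bottles}
The remaining closed surface with nonnegative Euler characteristic
is the Klein bottle. Every metric on it is conformal to
$\d s^2+\d t^2$ on one of the quotients
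\begin{equation}\label{eq: Mell}
M_\ell=\bbR^2\big/\bigl\langle\,(s,t)\mapsto(\pm2\ell-s,\ t+2\pi)\,\bigr\rangle,
\qquad \ell>0 .
\end{equation}
One can picture $M_\ell$ as the cylinder $[-\ell,\ell]\times\bbR/4\pi\bbZ$
with a cross-cap at each end.

Among Lawson's minimal surfaces~\cite{Lawson} is a Klein bottle
$\tilde\tau_{3,1}\subset S^4$, the bipolar surface of his
torus~$\tau_{3,1}$. Let $K(k)$ and $E(k)$ be the complete elliptic integrals
of modulus~$k$. Then $\tilde\tau_{3,1}$ is conformal to $M_{\ell_0}$ and has
area $W_0$, where
\begin{equation}\label{eq: W0}
\ell_0=K(\tfrac12),\qquad
W_0=8\pi E(\tfrac12)-3\pi K(\tfrac12)
=6\pi E\bigl(\tfrac{2\sqrt2}{3}\bigr)\approx6.682\,\pi .
\end{equation}
Jakobson, Nadirashvili, and Polterovich~\cite{JNP} showed that it is immersed
by first eigenfunctions, and El~Soufi, Giacomini, and Jazar~\cite{EGJ}
showed that its metric is, up to scale, the only extremal one for the first
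eigenvalue on the Klein bottle.

Breuning, Hirsch, and M\"ader-Baumdicker~\cite{BHM} proved that $W$ attains
its infimum among Klein bottles in $\bbE^n$ for each $n\ge4$.
Hirsch and M\"ader-Baumdicker then showed that $\tilde\tau_{3,1}$ is the
unique minimizer in its own conformal class, and they
conjectured~\cite[Conjecture 1.3]{HM} that it is the unique minimizer
among all Klein bottles. Ni and Wang~\cite{Ni-Wang-Klein} verified the
conjectured bound when the induced metric is flat. They also proved the weaker
bound $W>6\pi$, predicted by Kusner~\cite{Kusner}, for an interval of
conformal classes, and in~\cite{Ni-Wang-tori} they announce a proof
of $W>6\pi$ for all classes.

Here I prove the conjecture of Hirsch and M\"ader-Baumdicker
(see Theorem~\ref{thm: main}):
\begin{equation}\label{eq: main}
W(F)\ \ge\ 6\pi E\bigl(\tfrac{2\sqrt2}{3}\bigr)
\qquad\text{for every immersed Klein bottle $F$ in $S^n$,}
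\end{equation}
with equality only for the M\"obius images of $\tilde\tau_{3,1}$.

Modulo rotations, a M\"obius transformation of $S^n$ is a point of hyperbolic
$(n{+}1)$-space, which I call its \emph{centre}. In \S\ref{sec: moving},
the inequality of Li and Yau is extended to a centre that depends on the point
of~$M$. It is then used in two ways. When $\ell\ge\ell_0$
(\S\ref{sec: long}), $M_\ell$ contains a copy of each half of $M_{\ell_0}$.
Each copy is given its own centre, and the cylinder between them turns out to
make a nonnegative contribution. When $\ell<\ell_0$ (\S\ref{sec: short}),
the centre travels around a closed curve, obtained from a convex
minimization problem.

\begin{remark}[Earlier ideas that are used]
Balancing by a M\"obius transformation is due to Hersch~\cite{Hersch}, and its
variational form to Douady and Earle~\cite{Douady-Earle}. The proof of
Theorem~\ref{thm: moving} completes a square in the first variation formula,
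as does Simon's monotonicity formula~\cite{Simon}.
Using conformality to shift weight between the two coordinate derivatives
comes from \cite{Montiel-Ros} and~\cite{Bryant}. The separation of variables
for $\tilde\tau_{3,1}$ is in~\cite{JNP}; for the role of Lam\'e's equation
see also~\cite{Penskoi}. Ni and Wang~\cite{Ni-Wang-tori} study the curve of
averages of a balanced torus over parallel circles, and they propose the
circles used in \S\ref{sec: short} for the Klein bottle.
Lemma~\ref{lem: quartic} is close to their analysis of the first harmonic
of that curve. They keep the M\"obius transformation fixed.
\end{remark}

\section{Conformal volume with a moving centre}\label{sec: moving}

Let $\bbH$ be hyperbolic space, realized in the Lorentz space
$\bbR\times\bbE^{n+1}$ as the set of $a=(a^0,\vec a\,)$ with
$a^0=\sqrt{1+|\vec a\,|^2}$. A dot denotes the inner product of $\bbE^{n+1}$
or of $T_a\bbH$. For $a\in\bbH$ and $\xi\in S^n$, put
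$$
B(a,\xi)=\log(a^0-\vec a\cdot\xi),
\qquad
\psi_a(\xi)=\E^{-B(a,\xi)}(1,\xi)-a .
$$
Differentiating these formulae gives three standard facts about the Busemann
function~$B$.
\begin{itemize}
\item $\psi_a(\xi)=-\nabla_aB(a,\xi)$, and this is a unit vector in $T_a\bbH$.
\item $\psi_a$ is a M\"obius map from $S^n$ onto the unit sphere of $T_a\bbH$.
It multiplies lengths by $\E^{-B}$.
\item For fixed $\xi$, the covariant derivative of $\psi_a(\xi)$ in the
direction $v\in T_a\bbH$ is $-v^\circ$, where $v^\circ$ is the component
of $v$ orthogonal to $\psi_a(\xi)$.
\end{itemize}
For $M'\subset M$, let $V(a,M')$ be the area of $\psi_a{\circ}F$ on~$M'$.
The conformal volume of $F$ is $\sup_aV(a,M)$.

If $\lambda\ne0$ is a finite measure on $S^n$ without atoms, the function
$\int B(a,\xi)\,\d\lambda(\xi)$ of~$a$ has the positive definite Hessian
$\int|v^\circ|^2\,\d\lambda$. It tends to $+\infty$ along every geodesic ray
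and so, being convex, is proper. Its unique critical point is the
\emph{balance point} of $\lambda$, characterized by
$\int\psi_a\,\d\lambda=0$.

Now let $F:M\to S^n$ be an immersion of a closed surface, orientable or not,
and let $a:M\to\bbH$ be a Lipschitz map. Define a unit section $f$ of
$a^*T\bbH$, and a $1$-form $\sigma$ with values in that bundle, by
$$
f(p)=\psi_{a(p)}\bigl(F(p)\bigr),
\qquad
\sigma_p=\d\bigl(\psi_{a(p)}{\circ}F\bigr)_p\,.
$$
In the second formula the centre $a(p)$ is held fixed while differentiating.
Thus $\sigma_p$ is a conformal linear map with image orthogonal to $f(p)$.
If $D$ is the connection pulled back from $\bbH$, then
\begin{equation}\label{eq: sigma}
\sigma=Df+(\d a)^\circ .
\end{equation}

\begin{theorem}\label{thm: moving}
For every Lipschitz map $a:M\to\bbH$,
\begin{equation}\label{eq: moving}
W(F)\ \ge\ \int_M\Bigl(\tfrac12|\sigma|^2-\langle\d a,\sigma\rangle\Bigr)\,\d A .
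\end{equation}
The right side may be computed in any metric conformal to the induced one.
\end{theorem}

\begin{remark}
When $a$ is constant, the right side is $V(a,M)$, and \eqref{eq: moving}
is the inequality of Li and Yau.
\end{remark}

\begin{proof}
The last assertion is clear, so use the induced metric. Let $X(p)$ be the
gradient on $S^n$ of $B(a(p),\cdot)$ at $F(p)$, with tangential and normal
parts $X^\top$ and~$X^\perp$. The first variation formula
$\int\Div_MX\,\d A=-2\int H{\cdot}X\,\d A$ gives
\begin{equation}\label{eq: square}
W(F)=\int_M\bigl(1+\Div_MX-|X^\perp|^2\bigr)\,\d A
+\int_M|H+X^\perp|^2\,\d A .
\end{equation}
For fixed $a$, the function $B$ on the round sphere $(S^n,g_0)$ satisfies
$$
\operatorname{Hess}B=(a^0\E^{-B}-1)\,g_0-\d B\otimes\d B,
\qquad
|\d B|^2=2a^0\E^{-B}-1-\E^{-2B}.
$$
Since $\nabla_aB=-\psi_a$, the dependence of $a$ on $p$ contributes
$-\langle\d a,\sigma\rangle$ to the divergence. Therefore
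$$
\Div_MX=2(a^0\E^{-B}-1)-|X^\top|^2-\langle\d a,\sigma\rangle ,
$$
and the first integrand in \eqref{eq: square} equals
$\E^{-2B}-\langle\d a,\sigma\rangle$. Finally, $\E^{-2B}=\frac12|\sigma|^2$.
\end{proof}

The first use of this is to measure two parts of a surface
from two different centres.

\begin{theorem}\label{thm: two}
Let $N_0,N_1\subset M$ be disjoint compact domains with smooth boundary,
and let $N$ be the closure of $M\setminus(N_0\cup N_1)$. Suppose that
$u:M\to[0,1]$ is continuous, equals $i$ on $N_i$, and on $N$ is smooth,
harmonic, and without critical points. Let $a_i$ be the balance point of the
image under $F$ of the measure $|{*}\d u|$ on $\partial N_i$. Then
$$
W(F)\ \ge\ V(a_0,N_0)+V(a_1,N_1).
$$
If equality holds, then $\psi_{a_1}{\circ}F$ maps each gradient line
of $u$ in $N$ into a great circle.
\end{theorem}

\begin{proof}
Let $c:[0,1]\to\bbH$ be the geodesic from $a_0$ to $a_1$, and take
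$a=c\circ u$ in Theorem~\ref{thm: moving}. The domain $N_i$ contributes
$V(a_i,N_i)$. On $N$, put $\nu=\nabla u/|\nabla u|$. Conformality gives
$\frac12|\sigma|^2=|\sigma(\nu)|^2$, while $\d a=\dot c\,\d u$ and $\dot c$ is
parallel. By \eqref{eq: sigma},
$$
\tfrac12|\sigma|^2-\langle\d a,\sigma\rangle
=\sigma(\nu)\cdot D_\nu f
=|D_\nu f|^2+\bigl\langle\nabla u,\nabla(\dot c\cdot f)\bigr\rangle .
$$
Because $u$ is harmonic, the integral of the last term over $N$ is
$$
\dot c(1)\cdot\int_{\partial N_1}f\,|{*}\d u|
\ -\ \dot c(0)\cdot\int_{\partial N_0}f\,|{*}\d u| ,
$$
and both of these integrals vanish by the choice of $a_0$ and $a_1$.
This proves the inequality.

Equality forces $D_\nu f=0$ on $N$. Parallel transport along $c$ is induced
by the hyperbolic translations along~$c$, so $F$ then maps each gradient line
into an orbit of these translations (or to a point, if $a_0=a_1$). Under
$\psi_{a_1}$, such an orbit lies in a great circle through
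$\pm\dot c(1)/|\dot c(1)|$.
\end{proof}

\begin{remark}[A short proof for tori]
Theorem~\ref{thm: two} gives another proof of the inequality $W\ge2\pi^2$
of~\cite{Ni-Wang-tori}. Let $F$ be a conformal immersion of the quotient of the
$(s,t)$-plane by the lattice spanned by $2\pi(1,0)$ and $2\pi(x,y)$, with
$(x,y)$ in the usual fundamental domain. Li and Yau~\cite{Li-Yau} treated
$y\le1$. If $y>1$, take
$$
N_0=\bigl\{|t|\le\tfrac\pi2\bigr\},\qquad
N_1=\bigl\{|t-\pi y|\le\tfrac\pi2\bigr\},
$$
and let $u$ be affine in $t$ on the two gaps, which have equal width.
On $N_i$, the balance condition says that the $s$-average of
$f=\psi_{a_i}{\circ}F$ takes opposite values at the two ends of a $t$-interval
of length~$\pi$. Apply Wirtinger's inequality in $t$ to this average and in $s$
to the rest of~$f$. The result is
$2V(a_i,N_i)=\int_{N_i}|\nabla f|^2\ge\int_{N_i}|f|^2=2\pi^2$,
whence $W(F)\ge2\pi^2$.
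\end{remark}

\section{Long Klein bottles}\label{sec: long}

The facts about elliptic functions needed below are collected in
Appendix~\ref{app: elliptic}. In this section, $\sn$, $\cn$, and $\dn$
have modulus~$\frac12$, so that their quarter period is~$\ell_0$. The formula
\begin{equation}\label{eq: Phi}
\Phi(s,t)=\Bigl(\sqrt{\tfrac58}\,\sn s,\ \
\sqrt{\tfrac12}\,\E^{\iC t/2}\cn s,\ \
\sqrt{\tfrac12}\,\E^{\iC t}\dn s\Bigr)
\end{equation}
defines a map $\Phi:M_{\ell_0}\to S^4\subset\bbR\oplus\bbC^2$.
Put $\rho=\frac54-\frac12\sn^2s$. By \eqref{eq: Lame},
$\Phi_{ss}+\Phi_{tt}=-\rho\,\Phi$, so $|\nabla\Phi|^2=\rho$. Also
$|\Phi_t|^2=\frac12\rho$ and $\Phi_s\cdot\Phi_t=0$. Hence $\Phi$ is a conformal
minimal immersion, and \eqref{eq: mean} gives
\begin{equation}\label{eq: area}
W(\Phi)=4\pi\int_0^{\ell_0}\rho\,\d s=W_0 .
\end{equation}

Let $M^+$ be the M\"obius band obtained from
$[0,\ell_0]\times\bbR/4\pi\bbZ$ by identifying $(\ell_0,t)$ with
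$(\ell_0,t+2\pi)$. It is one half of $M_{\ell_0}$.

\begin{lemma}\label{lem: band}
Let $f:M^+\to S^n$ be a smooth conformal map with
$\int_0^{4\pi}f(0,t)\,\d t=0$. Then the area of $f$ is at least $\frac12W_0$.
Equality holds only if $f=A\circ\Phi$ for a linear isometry
$A:\bbE^5\to\bbE^{n+1}$.
\end{lemma}

\begin{proof}
Write $f=\sum_{j\in\bbZ}f_j(s)\,\E^{\iC jt/2}$. Then $f_0(0)=0$,
and $f_j(\ell_0)=0$ for odd~$j$. Consider the quadratic form
$\int_0^{\ell_0}\bigl(|\phi'|^2+\frac12\sn^2s\,|\phi|^2\bigr)\,\d s$.
Its least eigenvalue is
\begin{itemize}
\item $\frac54$, with eigenfunction $\sn$, under the condition $\phi(0)=0$;
\item $1$, with eigenfunction $\cn$, under the condition $\phi(\ell_0)=0$;
\item $\frac14$, with eigenfunction $\dn$, under no condition.
\end{itemize}
Indeed, each of these functions satisfies \eqref{eq: Lame}, is positive
on $(0,\ell_0)$, and has vanishing derivative at the free endpoints.
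Consequently, for every $j$,
$$
\int_0^{\ell_0}\bigl(|f_j'|^2+\tfrac14j^2|f_j|^2\bigr)\,\d s
\ \ge\ \int_0^{\ell_0}\rho\,|f_j|^2\,\d s .
$$
Summing over $j$ and using $|f|=1$ and \eqref{eq: area} gives
$\int|\nabla f|^2\ge W_0$. The area is half of this integral.

If equality holds, then $f=e\,\sn s+h(t)\cn s+g(t)\dn s$, where $e$ is
constant, $h''=-\frac14h$, and $g''=-g$. The five functions
$1$, $\sn^2$, $\sn\cn$, $\sn\dn$, $\cn\dn$ are linearly independent.
So $|f|=1$ means that $e$, $h(t)$, $g(t)$ are mutually orthogonal
for each $t$ and that
$$
|h|^2+|g|^2=1,\qquad |e|^2=|h|^2+\tfrac14|g|^2 .
$$
Thus $|h|$ and $|g|$ are constant, and $h$ and $g$ are circles about the origin
(possibly of radius zero). Since their frequencies differ, $h\cdot g\equiv0$
implies that they span orthogonal subspaces. Conformality at $s=0$ now reads
$|e|^2=\frac14|h|^2+|g|^2$. Hence $|h|^2=|g|^2=\frac12$ and $|e|^2=\frac58$,
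which is \eqref{eq: Phi} up to a linear isometry.
\end{proof}

\begin{theorem}\label{thm: long}
If $\ell\ge\ell_0$ and $F:M_\ell\to S^n$ is a conformal immersion, then
$W(F)\ge W_0$. Equality holds only if $\ell=\ell_0$, $n\ge4$, and $F$ is a
M\"obius transform of~$\Phi$.
\end{theorem}

\begin{proof}
Take $-\ell\le s\le\ell$ and $t\in\bbR/4\pi\bbZ$, and put $b=\ell-\ell_0$.
The domains $N_0=\{s\le-b\}$ and $N_1=\{s\ge b\}$ are isometric to $M^+$.

Suppose first that $b=0$, which is the case settled in~\cite{HM}. Let $a$ be
the balance point of the image of $\d t$ on the circle $s=0$, and put
$f=\psi_a{\circ}F$. Then $W(F)\ge V(a,M_\ell)\ge W_0$ by Lemma~\ref{lem: band}.
If equality holds, $f$ has the form $e\sn s+h\cn s+g\dn s$ on each half.
The data $e,h,g$ are determined by $f$ and $f_s$ along $s=0$, so they are the
same on the two halves, and $f=A\circ\Phi$.

Suppose that $b>0$. Apply Theorem~\ref{thm: two} with $u=(s+b)/(2b)$ for
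$|s|\le b$. The measure $|{*}\d u|$ is a constant multiple of $\d t$, so
Lemma~\ref{lem: band} gives $V(a_i,N_i)\ge\frac12W_0$ for $i=0,1$.
Thus $W(F)\ge W_0$.

If equality held, the smooth map $\phi=\psi_{a_1}{\circ}F$ would equal
$A\circ\Phi(s-b,t)$ on~$N_1$, and its $s$-curves would lie in great circles
for $|s|\le b$. Then $\phi$, $\phi_s$, $\phi_{ss}$ would be linearly dependent
at $s=b$. But these three vectors would be $h+g$, $e$, and $-h-\frac14g$,
which are independent.
\end{proof}

\section{Short Klein bottles}\label{sec: short}

In this section, $M_\ell$ is regarded as fibred by the circles
$t=\text{const}$, on which $s\in\bbR/4\ell\bbZ$. The symbols
$\fint\d s$ and $\fint\d t$ denote averages over $[0,4\ell]$ and $[0,2\pi]$.
The product of these intervals is a fundamental domain, of area $8\pi\ell$.
All decimal constants are exact.

\begin{theorem}\label{thm: short}
If $\ell<\ell_0$ and $F:M_\ell\to S^n$ is a conformal immersion,
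then $W(F)>W_0$.
\end{theorem}

\begin{proof}
The argument involves two parameters, $m\in[0,\frac14]$ and $\delta\in[0,1)$,
which will be fixed in the second step. Put
$$
\epsilon=\delta^2,\qquad \mu=\frac{\delta}{1-\delta},\qquad
\alpha=\sqrt{1+0.365\,\epsilon}\,.
$$
The elliptic functions and the integrals $K$ and $E$ now have
modulus $\sqrt m$. Put
\begin{equation}\label{eq: thetaP}
\vartheta(m)=\frac2\pi K,\qquad P(m)=\frac2\pi\bigl(2E-(1-m)K\bigr),
\end{equation}
so that $W_0=2\pi^2P(\frac14)$.

\smallskip
\emph{Step 1: The curve of centres.}
Let $\chi_0$ and $\chi_1$ be the positive multiples of $\dn(Ks/\ell)$ and
$\cn(Ks/\ell)$ that have mean square~$1$. They are orthogonal, and $\chi_1$
has mean zero. A smooth $2\pi$-periodic curve $a(t)$ in $\bbH$ defines a map
$M_\ell\to\bbH$, and hence a section $f(s,t)\in T_{a(t)}\bbH$ as
in~\S\ref{sec: moving}. Set
$$
g(t)=\fint\chi_0\,f\,\d s,\qquad h(t)=\fint\chi_1\,f\,\d s .
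$$
The reflection $s\mapsto2\ell-s$ preserves $\chi_0$ and changes the sign
of~$\chi_1$. By \eqref{eq: Mell},
\begin{equation}\label{eq: anti}
g(t+2\pi)=g(t),\qquad h(t+2\pi)=-h(t).
\end{equation}

Given $o\in\bbH$, identify every tangent space of $\bbH$ with
$T_o\bbH\simeq\bbE^{n+1}$ by parallel transport along geodesics from~$o$.
Lemma~\ref{lem: centres} in Appendix~\ref{app: centres} shows that there is
a unique choice of $o$ and of the curve $a$ for which
\begin{equation}\label{eq: gauge}
a(t)=\exp_o\bigl(\mu\,g(t)\bigr)\quad\text{for all $t$,}
\qquad\text{and}\qquad\fint g\,\d t=0 .
\end{equation}
It also shows that $g$ and $g'$ depend continuously on $(t,m,\mu)$.
Make this choice.

Put $r=\mu|g|$ and, where $g\ne0$, put $\nu=g/|g|$. After an isometry taking
$o$ to $(1,0)$, one has $a=(\cosh r,\ \sinh r\,\nu)$. Parallel transport sends
$\nu$ to $(\sinh r,\ \cosh r\,\nu)$ and sends $Y\perp\nu$ to $(0,Y)$.
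Differentiating, one finds that $a'$ is identified with
$r'\nu+\sinh r\,\nu'$, and that covariant differentiation along $a$ is
$$
D=\frac{\d}{\d t}+\Omega,\qquad
\Omega\,Y=\mu^2\,\frac{\cosh r-1}{r^2}\,
\bigl((Y{\cdot}g)\,g'-(Y{\cdot}g')\,g\bigr).
$$
This formula remains valid where $r=0$. The operator norm of the
skew-symmetric map $\Omega$, and the average of this norm, are
$$
\omega=\mu^2\,\frac{\cosh r-1}{r^2}\,|g\wedge g'|,
\qquad \eta=\fint\omega\,\d t .
$$
The number $\eta$ is continuous in $(m,\delta)$ and vanishes when $\delta=0$.

\smallskip
\emph{Step 2: The parameters.}
I claim that $m$ and $\delta$ can be chosen so that
\begin{equation}\label{eq: parameters}
\delta>0,\qquad \alpha=(1-\delta)\,\frac K\ell,\qquad
\alpha^2m=(1-\epsilon)\bigl(\tfrac12-\eta\bigr)_+^2\,,
\end{equation}
where $y_+=\max(y,0)$. The function $\alpha/(1-\delta)$ of $\delta$ increases
from $1$ to~$\infty$. Hence the equation $\alpha/(1-\delta)=\max(1,K/\ell)$
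defines $\delta$ as a continuous function of~$m$, and $\delta(\frac14)>0$
because $\ell<\ell_0$. With this $\delta$, the continuous function
$\alpha^2m-(1-\epsilon)(\frac12-\eta)_+^2$ of $m$ is nonpositive at $m=0$ and
positive at $m=\frac14$. Let $m<\frac14$ be a zero of it. If $\delta(m)$
vanished, one would have $\eta=0$ and $\alpha=1$, and so $m=\frac14$.
Thus $\delta>0$, and \eqref{eq: parameters} holds. Note that
$m\le\frac14(1-\epsilon)$.

\smallskip
\emph{Step 3: Reduction to the curve $g$.}
Put $w=a'/\mu$. By \eqref{eq: sigma}, $\sigma(\partial_s)=f_s$ and
$\sigma(\partial_t)=Df+\mu w^\circ$. These two vectors have the same length,
so the integrand in \eqref{eq: moving} equals
$$
\tfrac12(1-\delta)\,|f_s|^2+\tfrac12(1+\delta)\,|Df+\mu w^\circ|^2
-\mu\,w\cdot(Df+\mu w^\circ).
$$
Expand this, using $f\cdot Df=0$, and multiply by $2(1-\delta)$.
Theorem~\ref{thm: moving} becomes
\begin{equation}\label{eq: weighted}
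\begin{aligned}
\frac{(1-\delta)\,W(F)}{4\pi\ell}\ \ge\ \fint\!\!\fint
\Bigl[&(1-\delta)^2|f_s|^2+(1-\epsilon)|Df|^2\\
&+\epsilon\bigl(2\,w{\cdot}Df-|w|^2+(w{\cdot}f)^2\bigr)\Bigr]\,\d s\,\d t .
\end{aligned}
\end{equation}
By \eqref{eq: parameters}, the left side is $\alpha W(F)/(2\pi^2\vartheta)$.
Also, \eqref{eq: circle} gives
\begin{equation}\label{eq: s-energy}
(1-\delta)^2\fint|f_s|^2\,\d s\ \ge\
\alpha^2\Bigl(\frac P\vartheta-|g|^2-m|h|^2\Bigr).
\end{equation}

For the other terms, write the constant function as $1=c\,\chi_0+c_*\chi_*$,
where $c,c_*\ge0$, $c^2+c_*^2=1$, and $\chi_0,\chi_1,\chi_*$ are
orthonormal.\footnote{If $m=0$, then $c_*=0$, and the terms involving $\chi_*$
are to be omitted.}
Put $g_*=\fint\chi_*f\,\d s$. Since $a$ does not depend on $s$, one has
$\fint Df\,\d s=c\,Dg+c_*Dg_*$, and Bessel's inequality gives
$$
\fint|Df|^2\,\d s\ge|Dg|^2+|Dh|^2+|Dg_*|^2,
\qquad
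\fint(w{\cdot}f)^2\,\d s\ge(w{\cdot}g)^2 .
$$
The terms in $g_*$ are estimated by
$$
(1-\epsilon)|Dg_*|^2+2\epsilon c_*\,w{\cdot}Dg_*
\ \ge\ -\frac{\epsilon^2c_*^2}{1-\epsilon}\,|w|^2 .
$$
The terms in $h$ may be dropped, since \eqref{eq: anti},
Lemma~\ref{lem: twisted}, and \eqref{eq: parameters} give
$$
(1-\epsilon)\fint|Dh|^2\,\d t\ \ge\ \alpha^2m\fint|h|^2\,\d t .
$$
What remains of \eqref{eq: weighted} is
\begin{equation}\label{eq: reduced}
\frac{\alpha\,W(F)}{2\pi^2}\ \ge\
\alpha^2P(m)+\vartheta(m)\fint\bigl(I-\alpha^2|g|^2\bigr)\,\d t ,
\end{equation}
where
$$
I=(1-\epsilon)|Dg|^2+\epsilon\bigl(2c\,w{\cdot}Dg-|w|^2+(w{\cdot}g)^2\bigr)
-\frac{\epsilon^2c_*^2}{1-\epsilon}\,|w|^2 .
$$

\smallskip
\emph{Step 4: The estimate of $I$.}
Split $g'=g'_\parallel+g'_\perp$ into parts parallel and orthogonal to $g$,
taking $g'_\perp=0$ where $g=0$. The formulae of Step~1 give
$$
w=g'_\parallel+\frac{\sinh r}r\,g'_\perp,\qquad
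Dg=g'_\parallel+\cosh r\;g'_\perp .
$$
In particular, $w\cdot g=g\cdot g'$. Because $\cosh r\ge(\sinh r)/r$,
the quantity $Q=2\,w{\cdot}Dg-|w|^2$ satisfies
$|Dg|^2\ge Q\ge w{\cdot}Dg\ge|w|^2$. Therefore
$$
I\ \ge\ (1-\gamma)\,Q+\epsilon\,(g{\cdot}g')^2,
\qquad\text{where}\quad
\gamma=2\epsilon(1-c)+\frac{\epsilon^2c_*^2}{1-\epsilon}\,.
$$
By \eqref{eq: dn}, $c_*^2\le m^2/12\le(1-\epsilon)^2/192$. So $c>0.99$ and
$2(1-c)=2c_*^2/(1+c)\le1.01\,c_*^2$, which gives
\begin{equation}\label{eq: gamma}
\gamma\ \le\ \frac{1.01\,\epsilon\,c_*^2}{1-\epsilon}
\ \le\ 0.006\,\epsilon\,(1-\epsilon).
\end{equation}

Next, one has
$$
r\sinh2r-\sinh^2r-r^2\ \ge\ 4(\cosh r-1)^2 .
$$
Indeed, both sides are even and vanish to fourth order at $r=0$, and for
$j\ge2$ their coefficients of $r^{2j}/(2j)!$ are $(2j-1)2^{2j-1}$ and
$2^{2j+1}-8$. It follows that
$$
Q\ \ge\ |g'|^2+z^2,\qquad\text{where}\quad
z=\frac{2(\cosh r-1)}r\,|g'_\perp|=\frac{2\omega}\mu\,.
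$$
The term $z^2$ will be used twice. By \eqref{eq: gamma},
$$
1-\tfrac12(1-\delta)^2-\tfrac14(1+\delta)^2
=\tfrac14(1-\delta)(1+3\delta)\ \ge\ \tfrac14(1-\epsilon)\ \ge\ \gamma .
$$
Since $z\ge\mu\,|g\wedge g'|$, this yields
$$
(1-\gamma)\,z^2\ \ge\ \tfrac12(1-\delta)^2z^2+\tfrac14(1+\delta)^2z^2
\ \ge\ \frac\epsilon2\,|g\wedge g'|^2+\frac{(1-\epsilon)^2}{\epsilon}\,\omega^2 .
$$
Altogether,
$$
I\ \ge\ (1-\epsilon)|g'|^2
+\epsilon\Bigl(0.994\,|g'|^2+(g{\cdot}g')^2+\tfrac12|g\wedge g'|^2\Bigr)
+\frac{(1-\epsilon)^2}{\epsilon}\,\omega^2 .
$$
Recall that $g$ has mean zero. Apply Wirtinger's inequality to the first term,
Lemma~\ref{lem: quartic} to the second, and the Cauchy--Schwarz inequality to
the third. With $x=(1-\epsilon)\eta$, the result is
\begin{equation}\label{eq: I}
\fint\bigl(I-\alpha^2|g|^2\bigr)\,\d t\ \ge\ -0.08\,\epsilon+\frac{x^2}\epsilon\,.
\end{equation}

\smallskip
\emph{Step 5: Conclusion.}
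Put $P_0=P(\frac14)$. By \eqref{eq: numbers},
$$
P_0\ge\tfrac{17}{16},\qquad P(m)\ge P_0-0.26\,(\tfrac14-m),\qquad
1\le\vartheta(m)\le1.075 .
$$
Since $(\frac12-\eta)_+^2\ge\frac14-\eta$, the last equation in
\eqref{eq: parameters} gives
$$
\alpha^2(\tfrac14-m)\ \le\ \tfrac14(1.365)\,\epsilon+x .
$$
Also, $\alpha^2-\alpha\ge\frac12(\alpha^2-1)=0.1825\,\epsilon$.
Substituting these inequalities and \eqref{eq: I} into \eqref{eq: reduced},
one obtains
$$
\begin{aligned}
\frac{\alpha\,\bigl(W(F)-W_0\bigr)}{2\pi^2}
&\ \ge\ (\alpha^2-\alpha)P_0-0.26\,\alpha^2(\tfrac14-m)
-0.086\,\epsilon+\frac{x^2}\epsilon\\
&\ \ge\ (0.1939-0.0888-0.086)\,\epsilon-0.26\,x+\frac{x^2}\epsilon\\
&\ =\ 0.0022\,\epsilon+\frac{(x-0.13\,\epsilon)^2}{\epsilon}\,.
\end{aligned}
$$
This is positive because $\epsilon>0$.
\end{proof}

The two cases together give the conjecture.

\begin{theorem}\label{thm: main}
Let $F$ be a smooth immersion of the Klein bottle into $S^n$, $n\ge3$. Then
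$$
W(F)\ \ge\ 6\pi E\bigl(\tfrac{2\sqrt2}3\bigr).
$$
Equality holds if and only if $n\ge4$ and $F$ is, up to reparametrization and a
M\"obius transformation of $S^n$, Lawson's surface $\tilde\tau_{3,1}$
in a great $S^4$.
\end{theorem}

\begin{proof}
After reparametrization, $F$ is a conformal immersion of some $M_\ell$.
Theorems~\ref{thm: long} and~\ref{thm: short}, with \eqref{eq: area}, prove the
statement with $\Phi$ in place of $\tilde\tau_{3,1}$. Since $\tilde\tau_{3,1}$
is a minimal Klein bottle of area $W_0$ (see~\cite{JNP}), it attains equality,
and so it is equivalent to~$\Phi$.
\end{proof}

\begin{remark}[Consequences]
Every minimally immersed Klein bottle in a unit sphere has area at least that
of $\tilde\tau_{3,1}$. Moreover, in view of \cite{Li-Yau}
and~\cite{Ni-Wang-tori}, the minimum of $W$ in $S^n$, $n\ge4$, is now known for
each closed surface of nonnegative Euler characteristic. For the sphere,
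projective plane, torus, and Klein bottle, the values are
$$
4\pi\ <\ 6\pi\ <\ 2\pi^2\ <\ 6\pi E\bigl(\tfrac{2\sqrt2}3\bigr).
$$
Theorems~\ref{thm: moving} and~\ref{thm: two} hold in every genus, but I do not
know how to choose the centres for a general conformal structure
of negative Euler characteristic.
\end{remark}

\appendix
\section{Elliptic functions}\label{app: elliptic}

Let $0\le m\le\frac14$, and take the modulus to be $\sqrt m$.
The Jacobi functions satisfy $\cn^2=1-\sn^2$ and $\dn^2=1-m\sn^2$, and
they are eigenfunctions of the Lam\'e operator $L=-\d^2/\d u^2+2m\sn^2u$:
\begin{equation}\label{eq: Lame}
L\dn=m\dn,\qquad L\cn=\cn,\qquad L\sn=(1+m)\sn .
\end{equation}
Since $\int_0^K\dn^2u\,\d u=E$,
\begin{equation}\label{eq: mean}
\int_0^K(1+m-2m\sn^2u)\,\d u=2E-(1-m)K .
\end{equation}
The equality of the two expressions for $W_0$ in \eqref{eq: W0} is Landen's
transformation.

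On the circle $\bbR/4K\bbZ$, the function $\dn$ has no zeros, while $\cn$ and
$\sn$ have two each. By Sturm's oscillation theorem, $m$, $1$, and $1+m$ are
the three lowest eigenvalues of $L$ on this circle. Let $\phi$ be a smooth map
from the circle to a unit sphere, and let $g$ and $h$ be its coefficients
along $\dn$ and $\cn$, these functions being normalized to have mean
square~$1$. Then $\fint\phi\cdot L\phi\,\d u\ge1+m-|g|^2-m|h|^2$.
By \eqref{eq: mean} and \eqref{eq: thetaP}, this says that
\begin{equation}\label{eq: circle}
\fint|\phi_u|^2\,\d u\ \ge\ \frac{P(m)}{\vartheta(m)}-|g|^2-m|h|^2 .
\end{equation}

The number $c_*$ of \S\ref{sec: short} is the root mean square distance from
$1$ to the line spanned by $\dn$. Put $k'=\sqrt{1-m}\ge\frac12\sqrt3$.
Since $k'\le\dn\le1$,
\begin{equation}\label{eq: dn}
c_*^2\ \le\ \sup\Bigl|1-\frac{2\dn}{1+k'}\Bigr|^2
=\frac{m^2}{(1+k')^4}\ \le\ \frac{m^2}{12}\,.
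\end{equation}

Finally, the power series of $K$ and $E$ give
$$
\begin{aligned}
\vartheta(m)&=\sum_{j\ge0}\binom{-1/2}{j}^{\!2}m^j
=1+\frac m4+\frac{9m^2}{64}+\cdots,\\
P(m)&=\sum_{j\ge0}\binom{1/2}{j}^{\!2}m^j
=1+\frac m4+\frac{m^2}{64}+\frac{m^3}{256}+\cdots .
\end{aligned}
$$
The coefficients of $\vartheta$ and of $P'$ are positive and decreasing, and
$\sum_{j\ge2}m^j\le\frac1{12}$. Hence
\begin{equation}\label{eq: numbers}
\begin{gathered}
P(\tfrac14)\ge\tfrac{17}{16},\qquad
1\le\vartheta\le1+\tfrac1{16}+\tfrac9{64}\cdot\tfrac1{12}<1.075,\\
0<P'\le\tfrac14+\tfrac1{128}+\tfrac3{256}\cdot\tfrac1{12}<0.26 .
\end{gathered}
\end{equation}

\section{Existence of the curve of centres}\label{app: centres}

The construction is a Moreau--Yosida regularization of the balance point;
see~\cite{Jost} for such regularizations in nonpositive curvature.

\begin{lemma}\label{lem: centres}
For each $m\in[0,\frac14]$ and $\mu\ge0$, there are a unique $o\in\bbH$ and
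a unique smooth $2\pi$-periodic curve $a$ satisfying \eqref{eq: gauge}.
The point $o$ and the vectors $g(t)$ and $g'(t)$ in $T_o\bbH$ depend
continuously on $(t,m,\mu)$.
\end{lemma}

\begin{proof}
Put
$$
U_t(a)=\fint\chi_0(s)\,B\bigl(a,F(s,t)\bigr)\,\d s ,
$$
so that $g(t)=-\nabla U_t(a(t))$. This function is smooth in $(a,t,m)$ and
$2\pi$-periodic in~$t$, and $|\nabla U_t|\le1$. Since $\chi_0>0$ and
$F(\cdot,t)$ is an immersion, the discussion of balance points in
\S\ref{sec: moving} shows that $U_t$ is proper, with positive definite Hessian.
By convexity and compactness, it is proper uniformly in $(t,m)$.

Fix $o$. With the identifications of \S\ref{sec: short}, the first
condition in \eqref{eq: gauge} is the equation
\begin{equation}\label{eq: prox}
g=-\nabla U_t\bigl(\exp_o(\mu g)\bigr)
\end{equation}
for a vector $g\in T_o\bbH$. When $\mu>0$, it says that $a=\exp_o(\mu g)$ is a
critical point of
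$$
U_t(a)+\frac1{2\mu}\operatorname{dist}(o,a)^2 .
$$
This function of $a$ is proper and has positive definite Hessian. So
\eqref{eq: prox} has a unique solution, which is smooth in $(o,t,m,\mu)$ and
periodic in~$t$. The solution is smooth up to $\mu=0$ as well. Indeed, it lies
in the unit ball, on which the right side of \eqref{eq: prox} is a contraction
for small $\mu$, locally uniformly in~$o$.

Let $U_t^\mu(o)$ be the minimum of the last displayed function, and let
$U^0_t=U_t$. Then $\nabla U_t^\mu(o)=-g$ and
$U_t-\frac12\mu\le U_t^\mu\le U_t$. Moreover, $U_t^\mu$ is strictly convex.
To see this, note that $\operatorname{dist}^2$ is convex on $\bbH\times\bbH$.
The displayed function is then strictly convex in $(o,a)$, because its first
term is strictly convex along geodesics on which $a$ moves, and its second term
is strictly convex along those on which only $o$ moves. Minimizing over $a$
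preserves strict convexity.

Hence $\fint U_t^\mu\,\d t$ has exactly one critical point $o$, its minimum.
Being critical is the second condition in \eqref{eq: gauge}. The point $o$
depends continuously on $(m,\mu)$, by uniqueness and locally uniform
properness. The continuity of $g$ and $g'$ follows.
\end{proof}

\section{Two inequalities of Wirtinger type}\label{app: wirtinger}

\begin{lemma}\label{lem: twisted}
Let $\Omega(t)$, $0\le t\le2\pi$, be a continuous family of skew-symmetric
endomorphisms of $\bbE^{n+1}$ whose operator norm has average~$\eta$.
If $h:[0,2\pi]\to\bbE^{n+1}$ is $C^1$ and $h(2\pi)=-h(0)$, then
$$
\fint|h'+\Omega h|^2\,\d t\ \ge\ \bigl(\tfrac12-\eta\bigr)_+^2\fint|h|^2\,\d t .
$$
\end{lemma}

\begin{proof}
Assume that $\eta<\frac12$. Define rotations $R(t)$ by $R'=-\Omega R$ and
$R(0)=1$, and write $h=Ry$. Then $|h|=|y|$ and $|h'+\Omega h|=|y'|$, while
$y(2\pi)=-R(2\pi)^{-1}y(0)$. The rotation $R(2\pi)$ moves each unit vector
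through an angle of at most $2\pi\eta$. So the eigenvalues of $-R(2\pi)^{-1}$
have the form $\E^{2\pi\iC\beta}$ with $|\beta-\frac12|\le\eta$. In a unitary
eigenbasis, each component of $y$ has a Fourier expansion with frequencies in
$\beta+\bbZ$. All of these have absolute value at least $\frac12-\eta$.
\end{proof}

\begin{lemma}\label{lem: quartic}
If $g:\bbR/2\pi\bbZ\to\bbE^{n+1}$ is smooth and has mean zero, then
$$
\fint\Bigl(0.994\,|g'|^2+(g{\cdot}g')^2+\tfrac12|g\wedge g'|^2\Bigr)\,\d t
\ \ge\ 1.365\fint|g|^2\,\d t-0.08 .
$$
\end{lemma}

\begin{proof}
Write $g=\sum_{j\ne0}g_j\E^{\iC jt}$, and put $r_j=\sqrt2\,|g_j|$ for $j\ge1$.
Then $\fint|g|^2\,\d t=\sum r_j^2$ and $\fint|g'|^2\,\d t=\sum j^2r_j^2$.
After a translation of $t$, the first harmonic of $g$ is
$p\,e_1\cos t+q\,e_2\sin t$, with $e_1,e_2$ orthonormal and
$r_1^2=\frac12(p^2+q^2)$. Set
$$
X=-2\fint(g{\cdot}g')\sin2t\,\d t=2\fint|g|^2\cos2t\,\d t,
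\qquad
Z=\fint\langle g\wedge g',\,e_1\wedge e_2\rangle\,\d t .
$$
By the Cauchy--Schwarz inequality,
$$
\fint\Bigl((g{\cdot}g')^2+\tfrac12|g\wedge g'|^2\Bigr)\,\d t
\ \ge\ \tfrac12(X^2+Z^2)\ \ge\ 0.4\sqrt{X^2+Z^2}-0.08 .
$$
Inserting the Fourier series and using $g_0=0$ gives
$$
\bigl|X-\tfrac12(p^2-q^2)\bigr|\le2\sum_{j\ge1}r_jr_{j+2}\,,
\qquad
|Z-pq|\le\sum_{j\ge2}j\,r_j^2 .
$$
The vector $\bigl(\frac12(p^2-q^2),\,pq\bigr)$ has length $r_1^2$. Use
$2r_1r_3\le\frac1{14}r_1^2+14r_3^2$, and use $2r_jr_{j+2}\le r_j^2+r_{j+2}^2$
for $j\ge2$. The triangle inequality then yields
$$
\sqrt{X^2+Z^2}\ \ge\ \tfrac{13}{14}\,r_1^2-3r_2^2-18r_3^2
-\sum_{j\ge4}(j+2)\,r_j^2 .
$$
Thus the left side of the asserted inequality is at least
$\sum b_jr_j^2-0.08$, where
$$
b_1=0.994+\tfrac{13}{35},\qquad b_2=2.776,\qquad b_3=1.746,
$$
and $b_j=0.994j^2-0.4(j+2)$ for $j\ge4$. Every $b_j$ exceeds $1.365$.
\end{proof}

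\begin{thebibliography}{99}

\bibitem{BHM}
P.~Breuning, J.~Hirsch, and E.~M\"ader-Baumdicker,
\emph{Existence of minimizing Willmore Klein bottles in Euclidean four-space},
Geom. Topol. \textbf{21} (2017), 2485--2526.

\bibitem{Bryant}
R.~L. Bryant, \emph{On the conformal volume of $2$-tori}, arXiv:1507.01485.

\bibitem{Douady-Earle}
A.~Douady and C.~J. Earle,
\emph{Conformally natural extension of homeomorphisms of the circle},
Acta Math. \textbf{157} (1986), 23--48.

\bibitem{EGJ}
A.~El~Soufi, H.~Giacomini, and M.~Jazar,
\emph{A unique extremal metric for the least eigenvalue of the Laplacian
on the Klein bottle}, Duke Math. J. \textbf{135} (2006), 181--202.

\bibitem{Hersch}
J.~Hersch, \emph{Quatre propri\'et\'es isop\'erim\'etriques de membranes
sph\'eriques homog\`enes},
C. R. Acad. Sci. Paris S\'er. A \textbf{270} (1970), 1645--1648.

\bibitem{HM}
J.~Hirsch and E.~M\"ader-Baumdicker,
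\emph{A note on Willmore minimizing Klein bottles in Euclidean space},
Adv. Math. \textbf{319} (2017), 67--75; arXiv:1606.04745.

\bibitem{JNP}
D.~Jakobson, N.~Nadirashvili, and I.~Polterovich,
\emph{Extremal metric for the first eigenvalue on a Klein bottle},
Canad. J. Math. \textbf{58} (2006), 381--400.

\bibitem{Jost}
J.~Jost, \emph{Convex functionals and generalized harmonic maps into spaces
of nonpositive curvature}, Comment. Math. Helv. \textbf{70} (1995), 659--673.

\bibitem{Kusner}
R.~Kusner, \emph{Estimates for the biharmonic energy on unbounded planar
domains, and the existence of surfaces of every genus that minimize the
squared-mean-curvature integral}, Elliptic and Parabolic Methods in Geometry
(Minneapolis, 1994), A K Peters, 1996, pp.~67--72.

\bibitem{Lawson}
H.~B. Lawson, Jr., \emph{Complete minimal surfaces in $S^3$},
Ann. of Math. \textbf{92} (1970), 335--374.

\bibitem{Li-Yau}
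P.~Li and S.-T. Yau, \emph{A new conformal invariant and its applications to
the Willmore conjecture and the first eigenvalue of compact surfaces},
Invent. Math. \textbf{69} (1982), 269--291.

\bibitem{Marques-Neves}
F.~C. Marques and A.~Neves, \emph{Min-max theory and the Willmore conjecture},
Ann. of Math. \textbf{179} (2014), 683--782.

\bibitem{Montiel-Ros}
S.~Montiel and A.~Ros, \emph{Minimal immersions of surfaces by the first
eigenfunctions and conformal area}, Invent. Math. \textbf{83} (1986), 153--166.

\bibitem{Ni-Wang-Klein}
R.~Ni and P.~Wang, \emph{Willmore energy estimates for Klein bottles},
arXiv:2609.36519.

\bibitem{Ni-Wang-tori}
R.~Ni and P.~Wang, \emph{The Willmore conjecture for $2$-tori in the
$n$-sphere}, arXiv:2612.14351.

\bibitem{Penskoi}
A.~V. Penskoi, \emph{Generalized Lawson tori and Klein bottles},
J. Geom. Anal. \textbf{25} (2015), 2645--2666.

\bibitem{Simon}
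L.~Simon, \emph{Existence of surfaces minimizing the Willmore functional},
Comm. Anal. Geom. \textbf{1} (1993), 281--326.

\end{thebibliography}

\end{document}
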